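\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{exa}[defn]{Example}
\newtheorem{remark}[defn]{Remark}
\newcommand\C{\mathbb C}
\newcommand\F{\mathcal F}
\newcommand\E{\mathcal E}
\newcommand\K{\mathcal K}
\newcommand\Om{\Omega}
\newcommand\om{\omega}
\newcommand\ep{\varepsilon}
\newcommand\f{\varphi}
\newcommand\si{\sigma}
\newcommand\ga{\gamma}
\newcommand\we{\wedge}
\newcommand\sm{\setminus}
\newcommand\m{\mathrm m}
\newcommand\one{\mathbf 1}
\newcommand\demo{\noindent Proof: }
\newcommand\fin{\hfill$\blacktriangleright$\par\medskip}
\numberwithin{equation}{section}
\title{A local-to-global principle for the complex Monge-Amp\`ere equation
on compact K\"ahler manifolds}
\author{Claude}
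\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
We study the complex Monge-Amp\`ere equation on a compact K\"ahler manifold for measures which may charge pluripolar sets. We prove that a positive measure with the right total mass is the Monge-Amp\`ere measure of a quasi-plurisubharmonic function if and only if it is locally the Monge-Amp\`ere measure of a plurisubharmonic function. Thus the total mass is the only global obstruction. Up to normalization, the range of the operator does not depend on the K\"ahler class, and it is stable under sums and under absolute continuity. In dimension at least two, every measure in the range which charges a pluripolar set has infinitely many normalized potentials.

\section{Introduction}

Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n\ge2$ and let $V=\int_X\om^n$. In [CKZ] Cegrell, Ko\l odziej and Zeriahi showed that a function of Cegrell's class $\F$ on a subdomain of $X$ can be subextended to $X$ when its Monge-Amp\`ere mass does not exceed $V$. For functions of finite weighted energy they also controlled the Monge-Amp\`ere measure of the maximal subextension. This control is lost when the measure charges a pluripolar set. Their example is a Green function with two poles in a ball of $\C^2$. Its subextensions to $\mathbb P_2$ are singular along the line through the poles and have no Monge-Amp\`ere measure at all.

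One may ask whether such an obstruction belongs to the measure or only to the chosen potential. We show that it always belongs to the potential. Let $\mu$ be any positive measure of mass $V$. Our main result, Theorem \ref{main}, says that the equation
\begin{equation}\label{eq}
(\om+dd^c\f)^n=\mu
\end{equation}
has a solution in the domain of definition $DMA(X,\om)$ of the operator if and only if $\mu$ is, near each point, the Monge-Amp\`ere measure of a function from Cegrell's class $\E$. The measure may be entirely carried by a pluripolar set, and $X$ need not be projective.

For measures vanishing on pluripolar sets, (\ref{eq}) was solved by Guedj and Zeriahi [GZ], and Dinew [Di2] proved that their solution is unique up to a constant. The class $DMA(X,\om)$ was studied in [CGZ]. For measures charging pluripolar sets, the basic local result is the subsolution theorem of \AA hag, Cegrell, Czy\.z and Pham [ACCP]; see also [ACP]. On compact manifolds Coman and Guedj [CG] considered Dirac masses. They constructed solutions on particular manifolds and showed that Seshadri constants obstruct isotropic poles. For recent work on projective space see [Q]. The general problem is listed as open in [DGZ, Section 2.2].

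The proof begins with the local theory. In Section 2 we show that a measure carried by a pluripolar set has very many local potentials if it has one. In Section 3 we use a large number of them at once. This moves mass towards the pluripolar set while changing the solution of the equation as little as we wish. In Section 4 we repeat this operation infinitely often on $X$ and prove that the limit belongs to $DMA(X,\om)$.

The use of functions $\frac1k\log|f|$ in Section 2 goes back to the examples of discontinuity of the Monge-Amp\`ere operator due to Cegrell [Ce1] and Lelong [L]. The idea of changing a singularity repeatedly, deep inside its sublevel sets and without changing its mass, was suggested by the counterexample of Li and Xia [LX] to the zero mass conjecture.

\section{Local potentials of singular measures}

\subsection{Notation and known results}

We normalize $d^c$ so that $(dd^c\log|z|)^n=\delta_0$, and we always assume $n\ge2$. A finite positive measure is called \emph{regular} if it vanishes on pluripolar sets and \emph{singular} if it is carried by one. We write $\mu=\mu_r+\mu_s$ for the corresponding decomposition, and $u^{(t)}=\max(u,-t)$. Unless otherwise stated, convergence of plurisubharmonic (psh) functions is meant in $L^1_{loc}$.

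In Sections 2 and 3, $U\subset\C^n$ is a finite union of disjoint balls, $r$ is a continuous psh function on $U$, and
$$\Om=\{r<0\}\Subset U$$
has finitely many components. These are hyperconvex, and the classes of [Ce3] are defined componentwise. Thus $\E_0$ consists of the bounded psh functions with zero boundary values and finite mass $\m(u)=\int_\Om(dd^cu)^n$. The class $\F$ consists of the decreasing limits of sequences in $\E_0$ with bounded masses. The class $\E$ consists of the negative psh functions which locally agree with functions in $\F$; membership in it is a local property [B]. We write
$$[u_1,\dots,u_n]=dd^cu_1\we\dots\we dd^cu_n.$$
For any psh function $\psi$ we denote by
$$R(\psi)=\lim_{t\to\infty}\one_{\{\psi>-t\}}(dd^c\psi^{(t)})^n$$
its non-pluripolar Monge-Amp\`ere measure. For $\psi\in\F$ this is the regular part of $(dd^c\psi)^n$.

Fix $c>0$ with $c|z|^2\le1/2$ on $U$ and put $\rho=\sum_{j\ge1}2^{-j}\max(jr,c|z|^2-1)$. This is a continuous, locally strictly psh function in $\E_0$, and $\rho\ge-1$. For $u_j,u\in\F$ set
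$$I(u_1,\dots,u_n)=\int_\Om(-\rho)\,[u_1,\dots,u_n],\qquad I(u)=I(u,\dots,u).$$
We shall use the following results.

\begin{itemize}
\item[(A)] ([Ce3]) $\F$ is a convex cone and $\m^{1/n}$ is subadditive. If $u\in\F$ and $v$ is psh with $u\le v\le0$, then $v\in\F$ and $\m(v)\le\m(u)$. Also $\m(u^{(t)})=\m(u)$. The integral $\int u_0[u_1,\dots,u_n]$ is symmetric in $u_0,\dots,u_n\in\F$, so $I$ is decreasing in each argument. A decreasing sequence in $\F$ with bounded masses has its limit in $\F$. Along such sequences the mixed measures, their masses and their integrals against functions in $\E_0$ converge. Every regular measure is the Monge-Amp\`ere measure of exactly one function in $\F$.

\item[(B)] ([ACCP], Lemmas 4.1, 4.4 and Theorem 4.14) The singular part of $[u_1,\dots,u_n]$ is carried by $\{u_1=\dots=u_n=-\infty\}$, and it increases when the $u_j$ decrease. If $w\in\F$ and $0\le\mu\le(dd^cw)^n$, then $\mu=(dd^cu)^n$ for some $u\in\F$ with $u\ge w$.

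\item[(C)] ([BT2]) Non-pluripolar products are local in the plurifine topology. Moreover
$$R(\max(a,b))\ge\one_{\{a\ge b\}}R(a)+\one_{\{a<b\}}R(b)$$
(Demailly's inequality). In particular, if $a\le b$ then $R(a)\le R(b)$ on $\{a=b\}$.

\item[(D)] ([X] and [NP], Proposition 3.1) If $a\le b$ belong to $\F$ and $y$ is psh with $-1\le y\le0$, then
$$\int_\Om(b-a)^n\,dd^c\rho\we(dd^cy)^{n-1}\le n!\,\big(I(a)-I(b)\big).$$
\end{itemize}

For uniformly bounded psh functions we write $a_k\Rightarrow a$ if
$$\sup_y\int_K|a_k-a|\;dd^c|z|^2\we(dd^cy)^{n-1}\longrightarrow0\qquad\text{for every }K\Subset\Om,$$
where $y$ runs over the psh functions with $-1\le y\le0$. This is Xing's convergence in $C_{n-1}$-capacity [X]. It holds for decreasing sequences [BT1]. It implies $a_k\to a$ and, after one integration by parts, $(dd^ca_k)^n\to(dd^ca)^n$ weakly.

\begin{lem}\label{basic}
1) If $a\le b$ belong to $\F$ and $(dd^ca)^n\le(dd^cb)^n$, then $a=b$.

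2) Let $a\in\F$ have a regular Monge-Amp\`ere measure. If $b\le0$ is psh and $R(b)\ge(dd^ca)^n$ on $\{a<b\}$, then $b\le a$.

3) If negative psh functions $\psi_k$ converge to $\psi$, then they converge in measure with respect to every regular measure $\si$.

4) The sets $\{u\in\F:\m(u)\le C\}$ are compact. For $\chi\in\E_0$ the functional $\int(-\chi)(dd^cu)^n$ is lower semicontinuous on $\F$. For $g\in\F$ the functional $I$ is continuous in each argument separately on $\{u\in\F:u\ge g\}$.
\end{lem}

\demo 1) follows from (D). To get 2), apply (C) and 1) to $a$ and $\max(a,b)$.

3) This is Cegrell's argument ([Ce2], Lemma 5.2). After truncation we may assume that the $\psi_k$ are uniformly bounded. Let $f$ be a weak cluster point in $L^2(\si)$. Suitable convex combinations of tails of the sequence converge to $f$ $\si$-almost everywhere. They also converge to $\psi$ in $L^1_{loc}$, so their upper limit equals $\psi$ outside a pluripolar set. Hence $f=\psi$, and $\int\psi_k\,d\si\to\int\psi\,d\si$. Since $\psi_k\le\hat\psi_k:=(\sup_{l\ge k}\psi_l)^*\searrow\psi$, the convergence holds in $L^1(\si)$.

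4) Relative compactness follows from (D) with $b=0$. Closedness and semicontinuity follow from (A), applied to $\hat u_k\searrow u$. Finally $I(u_1,\dots,u_n)=\int(-u_1)[\rho,u_2,\dots,u_n]$. The last measure is regular by (B) and integrates $g$, so 3) and dominated convergence apply. \fin

\subsection{Changing the potential}

The next theorem says that a singular measure has potentials which are almost equal to a bounded function. They become very negative only on sets of small capacity.

\begin{thm}\label{wires}
Let $u\in\F$ be such that $\mu=(dd^cu)^n$ is singular, and let $M>0$. Then there are $w_k\in\F$ with $(dd^cw_k)^n=\mu$ and
$$w_k^{(t)}\Rightarrow u^{(M)}\qquad\text{for every }t\ge M.$$
\end{thm}

For the proof we introduce functions which behave like $\max(\log|f|,g)$ with $f$ holomorphic.

\begin{defn}
Let $g\le h$ belong to $\F$. We say that $h$ is flat over $g$ if $dd^ch$ puts no mass on $\{h>g\}$.
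\end{defn}

\begin{lem}\label{flat}
Let $h_1,\dots,h_k$ be flat over $g$. Below $Y$ stands for any list of functions in $\F$ of the appropriate length.

1) If $k<n$ and $a,b\in\F$ agree on $\{h_1=\dots=h_k=g\}$, then
$$[a,h_1,\dots,h_k,Y]=[b,h_1,\dots,h_k,Y].$$

2) If $k=n$, then $(dd^c\max_jh_j)^n=[h_1,\dots,h_n]$.
\end{lem}

\demo If $h$ is flat over $g$, then the regular part of $[h,u_2,\dots,u_n]$ vanishes on the plurifine open set $\{h>g\}$. This is clear where the $u_j$ are smooth. The general case follows by truncation, (C), local regularization of the $u_j$ and quasicontinuity [BT2].

Hence for $\chi\in\E_0$ the measure $[\chi,h_1,\dots,h_k,Y]$, which is regular by (B), is carried by $\{h_1=\dots=h_k=g\}$. So $a$ and $b$ have the same integral against it. Now 1) follows by integration by parts, because test functions are differences of functions in $\E_0$ [Ce3].

Let $W_j=\max(h_1,\dots,h_j)$. We show by induction that $[W_j,\dots,W_j,Y]=[h_1,\dots,h_j,Y]$, where $W_j$ occurs $j$ times. On $\{W_j>W_{j-1}\}$ we have $W_j=h_j>g$, so $W_j$ is flat over $W_{j-1}$. Using 1), the induction hypothesis and 1) again, we get
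\begin{align*}
[W_j,\dots,W_j,Y]&=[W_j,W_{j-1},\dots,W_{j-1},Y]\\
&=[W_j,h_1,\dots,h_{j-1},Y]=[h_j,h_1,\dots,h_{j-1},Y].
\end{align*}
\fin

\begin{lem}\label{dense}
Let $g\le v$ belong to $\F$. The functions which are flat over $g$ are dense in the compact set $\mathcal P=\{h\in\F:g\le h\le v\}$.
\end{lem}

\demo Put $Q(a,b)=I(a,b,\rho,\dots,\rho)$ and
$$\Delta(h)=Q(h,g)-Q(h,h)=\int_\Om(h-g)\,[h,\rho,\dots,\rho]\ge0 .$$
If $\Delta(h)=0$ then $h$ is flat over $g$. By Lemma \ref{basic} the function $\Delta$ is upper semicontinuous on $\mathcal P$. By Baire's theorem it is therefore enough to approximate a given $h\in\mathcal P$ by elements of $\mathcal P$ on which $\Delta$ is small.

Fix $B>0$ and $0<\lambda<1$. Let $K=1+B/(1-\lambda)$ and $H=h^{(K)}$. We claim that there are negative psh functions $p_j$ and $e_j$ such that
\begin{equation}\label{pe}
p_j\to H,\qquad e_j\to0,\qquad p_j+e_j\le H,
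\end{equation}
and such that on each component $p_j$ is a positive multiple of $\log|f|$ with $f$ holomorphic.

By [Ce3] there are continuous $G_l\in\E_0$ decreasing to $H$. Let $H_l$ be $\max(G_l,lr)$ on $\Om$ and $lr$ on $U\sm\Om$. These are continuous psh functions on $U$ which decrease to $H$ on $\Om$. Given $\tau>0$, let $e\in\F$ solve
$$(dd^ce)^n=\one_{\{H<H_l-\tau\}}(dd^cH)^n.$$
Lemma \ref{basic}, 2) gives $H_l-\tau+e\le H$. As $l\to\infty$ we have $\m(e)\to0$, so $e\to0$ by (D). On each ball of $U$ the function $H_l-2\tau$ is a limit of functions $\frac1k\log|f|$ ([H], Theorem 4.2.13). By Hartogs' lemma these are eventually less than $H_l-\tau$ on $\Om$. Taking $\tau$ small and then $l$ large we obtain (\ref{pe}).

Now set
$$c_j=\max(p_j+e_j,\ \lambda H-B)+\lambda(h-H).$$
On the open set $\{h<1-K\}$ we have $\lambda H-B>H$, so $c_j=\lambda h-B$ there. On $\{h>-K\}$ we have $dd^ch=dd^cH$. These two sets cover $\Om$, so $dd^cc_j\ge0$ and $c_j$ is psh. Moreover $c_j\le\lambda h$ and $c_j\le\max(p_j,-B)$. Therefore
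$$h_j:=\max\big(c_j+(1-\lambda)h,\ g\big)\in\mathcal P,\qquad h_j\le b_j:=\max(p_j,g^{(B)}).$$
Since $p_j+e_j+h-\lambda H\le h_j\le h$, every cluster point of $(h_j)$ lies between $(2-\lambda)h$ and $h$. The function $b_j$ is flat over $g^{(B)}$ and tends to $h^{(B)}$. Hence
$$Q(h_j,h_j)\ge Q(b_j,b_j)=Q(b_j,g^{(B)})\longrightarrow Q(h^{(B)},g^{(B)}),$$
and so
$$\limsup_j\Delta(h_j)\le(2-\lambda)Q(h,g)-Q(h^{(B)},g^{(B)}).$$
The right hand side tends to $0$ as $\lambda\to1$ and $B\to\infty$. \fin

\noindent Proof of the theorem. Fix $t\ge M$ and $0<\delta<1$, and put $g=u/\delta$. By Lemma \ref{dense} and the separate continuity of $I$ we can choose, one after another, functions $h_2,\dots,h_n\le u$ which are flat over $g$ and satisfy
\begin{equation}\label{h2}
I(a,h_2,\dots,h_n)\le I(a,u,\dots,u)+\delta\qquad\text{for }a\in\{u,\ u^{(M)},\ g^{(t)}\}.
\end{equation}
Let
$$v=\max(u,\ \delta h_2-M),\qquad\text{so that}\qquad u^{(M)}+\delta h_2\le v\le u^{(M)}.$$
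In the same way choose $h_1\le v$, flat over $g$, with
\begin{equation}\label{h1}
I(h_1,b,h_3,\dots,h_n)\le I(v,b,h_3,\dots,h_n)+\delta\qquad\text{for }b\in\{h_2,\ h_2^{(t)}\}.
\end{equation}
Put $W=\max_jh_j\le u^{(M)}$. Observe that $v=u$ on $\{h_2=g\}$. So Lemma \ref{flat} gives
$$(dd^cW)^n=[h_1,\dots,h_n],\qquad [v,h_2,\dots,h_n]=[u,h_2,\dots,h_n].$$
These identities and (B) show that $(dd^cW)^n\ge\mu$. Together with (\ref{h2}) and (\ref{h1}) they also give $I(W)\le I(u)+2\delta$. By (B) there is $w\ge W$ in $\F$ with $(dd^cw)^n=\mu$, and then
\begin{equation}\label{e1}
I(W)-I(w)\le2\delta .
\end{equation}

Next we estimate $W^{(t)}$, which is at most $u^{(M)}$. By monotonicity, (\ref{h1}), Lemma \ref{flat} and (\ref{h2}),
\begin{align*}
I(W^{(t)})&\le I(h_1,h_2^{(t)},h_3,\dots,h_n)\\
&\le\delta+I(u^{(M)},h_2,\dots,h_n)+\delta\,I(h_2,h_2^{(t)},h_3,\dots,h_n)\\
&=\delta+I(u^{(M)},h_2,\dots,h_n)+\delta\,I(g^{(t)},h_2,\dots,h_n)\\
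&\le I(u^{(M)},u,\dots,u)+3\delta+\delta t\int_\Om[\rho,u,\dots,u].
\end{align*}
The current $dd^cu^{(M)}$ vanishes on the open set $\{u\ne u^{(M)}\}$, so integration by parts gives $I(u^{(M)},u,\dots,u)=I(u^{(M)})$. Thus, for fixed $t$,
\begin{equation}\label{e2}
I(W^{(t)})-I(u^{(M)})=O(\delta).
\end{equation}
Outside a pluripolar set $|w^{(t)}-u^{(M)}|\le(w-W)+(u^{(M)}-W^{(t)})$. So (D), (\ref{e1}) and (\ref{e2}) show that $w^{(t)}\Rightarrow u^{(M)}$ as $\delta\to0$. Since $|w^{(t)}-u^{(M)}|$ increases with $t\ge M$, a diagonal sequence works for all $t$. \fin

\section{Sweepings of a singular measure}

\begin{defn}
A sweeping of a singular measure $\mu$ on $\Om$ is a finite sum
$$\nu=\sum_i(dd^cu_i^{(M_i)})^n,\qquad\text{where }\ u_i\in\F,\quad M_i>0,\quad\sum_i(dd^cu_i)^n=\mu.$$
\end{defn}

By (A) a sweeping is regular, has the same mass as $\mu$, and satisfies
\begin{equation}\label{sw}
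\int(-\chi)\,d\nu\le\int(-\chi)\,d\mu\qquad\text{for }\chi\in\E_0 .
\end{equation}
We now construct sweepings which are close to $\mu$ but act on potentials in the same way as a given sweeping $\nu$.

\begin{thm}\label{U}
Let $u\in\F$ be such that $\mu=(dd^cu)^n$ is singular, and let $\nu=(dd^cu^{(M)})^n$. Let $\si_1,\si_2,\dots$ be regular measures on $\Om$. Then there are sweepings $\nu_k$ of $\mu$ with the following properties:

$(i)$ $\int\rho\,d\nu_k\to\int\rho\,d\mu$;

$(ii)$ if $l$ is fixed and $\psi_k$ are negative psh functions with $R(\psi_k)\ge\si_l+\nu_k$, then every cluster point $\psi$ of $(\psi_k)$ satisfies $R(\psi)\ge\si_l+\nu$.
\end{thm}

We first describe the effect of a single function from Theorem \ref{wires}.

\begin{lem}\label{one}
Let $u$, $M$ and $w_k$ be as in Theorem \ref{wires}, let $a=u^{(M)}$, and let $\si$ be a regular measure. Suppose that the psh functions $\psi_k$ converge to $\psi$ and that
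$$\psi_k\le w_k,\qquad R(\psi_k+a)\ge\si.$$
Then $R(\psi+a)\ge\si+(dd^ca)^n$.
\end{lem}

\demo Fix $s>0$, $0<\tau<1$ and $t\ge M$ with $\tau t>s+1$. Put
$$p_k=\psi^{(s)}+\tau a+(1-\tau)w_k^{(t)}-\ga_k,\qquad b_k=\max(\psi_k+a,\ p_k).$$
By Lemma \ref{basic}, 3) we can let $\ga_k\in(0,1]$ tend to $0$ so slowly that
$$\si\big(\{\psi>-s\}\cap\{\psi_k+a\le p_k\}\big)\to0.$$
Since $R(w_k)=0$, the measure $(dd^cw_k^{(t)})^n$ is carried by $\{w_k\le-t\}$. On this set $\psi_k+a\le-t+\tau a<p_k$. Therefore (C) gives
$$(dd^cb_k)^n\ge\one_{\{\psi_k+a>p_k\}}\,\si+(1-\tau)^n(dd^cw_k^{(t)})^n.$$
We have $p_k\le b_k\le\max(\hat\psi_k+a,p_k)$ with $\hat\psi_k\searrow\psi$, so $b_k\Rightarrow\psi^{(s)}+a$. Passing to the limit,
$$\big(dd^c(\psi^{(s)}+a)\big)^n\ge\one_{\{\psi>-s\}}\,\si+(1-\tau)^n(dd^ca)^n.$$
Restrict this inequality to $\{\psi>-s\}$, then let $\tau\to0$ and $s\to\infty$. \fin

\begin{remark}\label{closed}
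For $u=w_k=0$ the lemma reduces to the known fact that the condition $R(\psi)\ge\si$ is closed.
\end{remark}

The function $a$ is the same in the hypothesis and in the conclusion of the lemma. So the lemma can be used $N$ times while $a$ is added only once. We take $a$ with mass of order $1/N$, and it disappears in the limit.

\medskip
\noindent Proof of the theorem. Fix a metric on $L^1_{loc}(\Om)$ and an open set $\Om'\Subset\Om$ which meets every component. Fix $k$, and let $\K$ be the compact set of negative psh functions with $\int_{\Om'}|\psi|\le k$. For $l\le k$ let $\mathcal O^l$ be the open $1/k$-neighbourhood of the closed set $\{\psi\le0:R(\psi)\ge\si_l+\nu\}$. It is enough to find a sweeping $\nu_k$ with $|\int\rho\,d(\nu_k-\mu)|<1/k$ such that
\begin{equation}\label{goal}
\psi\in\K,\quad l\le k,\quad R(\psi)\ge\si_l+\nu_k\qquad\Longrightarrow\qquad\psi\in\mathcal O^l.
\end{equation}

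Let $(w_j)$ be given by Theorem \ref{wires}. For an integer $N$ put $\ep=N^{-1/n}$ and $a=\ep u^{(M)}$, so that $(dd^ca)^n=\nu/N$. For indices $j_1,\dots,j_N$ to be chosen and $0\le i\le N$, let
$$\K_i^l=\Big\{\psi\in\K:\ \psi\le\ep w_{j_1},\dots,\psi\le\ep w_{j_i},\quad R(\psi+a)\ge\si_l+\Big(1-\frac iN\Big)\nu\Big\}.$$
As $N\to\infty$ we have $a\to0$. By compactness and Remark \ref{closed} we can fix $N$ so large that $\K_0^l\subset\mathcal O^l$ for all $l\le k$.

Suppose that $j_1,\dots,j_{i-1}$ have been chosen so that $\K^l_{i-1}\subset\mathcal O^l$ for $l\le k$. Apply Lemma \ref{one} to the functions $\ep w_j$. It shows that, as $j_i\to\infty$, any cluster point of elements of $\K_i^l$ belongs to $\K_{i-1}^l$. So for $j_i$ large enough $\K_i^l\subset\mathcal O^l$ for $l\le k$. After $N$ steps we have $\K_N^l\subset\mathcal O^l$.

Now define
$$\nu_k=\sum_{i=1}^N\big(dd^c(\ep w_{j_i}^{(D)})\big)^n .$$
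This is a sweeping of $\mu$, and $\int\rho\,d\nu_k\to\int\rho\,d\mu$ as $D\to\infty$. If $\psi\in\K$ and $R(\psi)\ge\si_l+\nu_k$, then $\psi\le\ep w_{j_i}^{(D)}$ for every $i$, by Lemma \ref{basic}, 2). Any cluster point of such functions as $D\to\infty$ therefore belongs to $\K_N^l$. So (\ref{goal}) holds for large $D$. \fin

\section{The equation on a compact K\"ahler manifold}

\subsection{The main theorem}

We write $\om_\f=\om+dd^c\f$. Following [CGZ], an $\om$-psh function $\f$ belongs to $DMA(X,\om)$ if there is a measure $MA(\f)$ such that $\om_{\phi_j}^n\to MA(\f)$ weakly for every sequence of bounded $\om$-psh functions $\phi_j\searrow\f$.

\begin{thm}\label{main}
Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $\mu$ be a positive measure on $X$ of mass $V=\int_X\om^n$. The following are equivalent:

$(i)$ $\mu=MA(\f)$ for some $\f\in DMA(X,\om)$;

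$(ii)$ every point has a neighbourhood on which $\mu=(dd^cu)^n$ for some function $u$ of the class $\E$;

$(iii)$ $\mu$-almost every point has a neighbourhood on which $\mu$ is absolutely continuous with respect to $(dd^cw)^n$ for some function $w$ of the class $\E$.

If these conditions hold and $\mu$ charges a pluripolar set, then there are infinitely many solutions in $(i)$, no two of which differ by a constant.
\end{thm}

Clearly $(ii)$ implies $(iii)$. We prove $(iii)\Rightarrow(i)$ and the last statement in Section 4.3, and the easier implication $(i)\Rightarrow(ii)$ in Section 4.4. To apply the local results we first replace $\om$ by a current which vanishes on a large open set.

\begin{lem}\label{cells}
Let $\lambda$ be a finite positive measure on $X$. There are a continuous $\om$-psh function $\ell$ and an open set $\Om\subset X$, biholomorphic to a set $\{r<0\}$ as in Section 2, such that:

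1) $\lambda(X\sm\Om)=0$, and $\om_\ell=0$ on $\Om$;

2) if $b$ is psh on $\Om$ and $r\le b\le0$, then $b$, extended by zero, is $\om_\ell$-psh on $X$.
\end{lem}

\demo There are constants $\ep_0,C>0$ with the following property. For each $x\in X$ there are a coordinate ball $U_x\supset B(x,\ep_0)$ and a function $\ell_x$ on $U_x$ with
$$dd^c\ell_x=-\om,\qquad -C\,d(x,\cdot)^2\le\ell_x\le-C^{-1}d(x,\cdot)^2.$$
For small $\ep$ choose points $x_1,\dots,x_q$ such that each point of $X$ is within $\ep$ of at least two of them. Let $\ell_a=\ell_{x_a}+c_a$, where $|c_a|\le\ep^2$. Let $\ell$ be the maximum of those $\ell_a$ for which $d(x_a,\cdot)<\ep_0$, and let $\ell^a$ be the same maximum with the index $a$ left out. Only indices with $d(x_a,\cdot)=O(\ep)$ can realize these maxima. Hence $\ell$ and $\ell^a$ are continuous and $\om$-psh.

The function $r_a=\ell^a-\ell_a$ is psh on $U_{x_a}$, and $\Om_a=\{r_a<0\}\Subset U_{x_a}$. The sets $\Om_a$ are disjoint. They are semianalytic, so they have finitely many components. On $\Om_a$ we have $\ell=\ell_a$. The complement of $\Om=\bigcup\Om_a$ lies in the union of the sets $\{\ell_a=\ell_{a'}\}$, $a\ne a'$, and these are $\lambda$-null for a generic choice of the $c_a$. This gives 1).

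Realize the $U_{x_a}$ as disjoint balls in $\C^n$, and let $r=r_a/q$ on the ball with index $a$. If $r\le b\le0$, then $\ell+q\one_{\Om_a}b$ equals $\max(\ell_a+qb,\ell^a)$ on $\Om_a$ and $\ell^a$ elsewhere. So it is $\om$-psh. Averaging over $a$ gives 2). \fin

We apply the lemma with some $\lambda\ge\mu$. Subtracting $\ell$ identifies $\om$-psh functions with $\om_\ell$-psh functions and does not change their measures. \emph{Until the end of Section 4.4 we write $\om$ for $\om_\ell$.} Thus $\om$ is a closed positive current with continuous potentials which vanishes on $\Om$, and $\om$-psh functions are psh on $\Om$. The class $\F$ refers to $\Om$.

Products of the currents $\om_\psi$ are understood in the non-pluripolar sense, and we put $R(\psi)=\om_\psi^n$. On $\Om$ this agrees with the earlier notation. These products are multilinear and have mass at most $V$ [BEGZ]. Statement (C), Lemma \ref{basic}, 3) and Remark \ref{closed} are local, so they hold on $X$. We also need four global results.

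\begin{itemize}
\item[(E)] ([GZ], [Di2]) For a regular measure $\lambda$ of mass $V$ there is exactly one $\om$-psh function $\psi=\Phi(\lambda)$ with $R(\psi)=\lambda$ and $\sup_X\psi=0$. For this function all the measures $\om_\psi^j\we\om^{n-j}$ have mass $V$.

\item[(F)] ([Di1] and [BEGZ], Proposition 1.11) If $\lambda$ is regular, $R(\psi_0)\ge f_0\lambda$ and $R(\psi_1)\ge f_1\lambda$, then $R((1-\ep)\psi_0+\ep\psi_1)\ge f_0^{1-\ep}f_1^\ep\lambda$ for $0<\ep<1$.

\item[(G)] ([BT2], [X]; see [DDL], Section 2) If $\psi_k\to\psi$ in Bedford-Taylor capacity, for instance if $\psi_k\searrow\psi$, then for continuous $f\ge0$ and all $j,t$
$$\liminf_k\int_{\{\psi_k>-t\}}f\,\om_{\psi_k}^j\we\om^{n-j}\ge\int_{\{\psi>-t\}}f\,\om_\psi^j\we\om^{n-j}.$$
In particular $R(\psi_k)\to R(\psi)$ weakly if $R(\psi)$ has mass $V$.

\item[(H)] ([WN]) If $\psi\le\psi'$, then $\int_XR(\psi)\le\int_XR(\psi')$.
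\end{itemize}

\subsection{A criterion for the domain of definition}

The measure
$$T(\psi)=\sum_{j=0}^{n-1}\om_\psi^j\we\om^{n-j}$$
is supported in $X\sm\Om$ and has mass at most $nV$. A logarithmic pole along a line, as in the example of [CKZ], makes this mass strictly smaller.

\begin{prop}\label{crit}
Let $\f\le-1$ be $\om$-psh, and let $v\in\F$ have a singular Monge-Amp\`ere measure. Assume that
$$\f\le v\ \text{ on }\Om,\qquad\int_XT(\f)=nV,\qquad\int_XR(\f)+\m(v)\ge V.$$
Then $\f\in DMA(X,\om)$ and $MA(\f)=R(\f)+(dd^cv)^n$.
\end{prop}

\demo We first show that if $s\in\F$ has a singular Monge-Amp\`ere measure and $\f\le s$ on $\Om$, then
\begin{equation}\label{loss}
\m(s)\le V-\int_XR(\f).
\end{equation}
Take continuous $s_j\in\E_0$ decreasing to $s$ and extend them by zero. Fix $A\ge1$, and let $\theta_j$ be the largest $A\om$-psh function below $s_j$. These functions decrease to some $\theta\ge\f$. By Lemma \ref{cells} the function $b_j=\max(s_j,Ar)$, extended by zero, is $A\om$-psh, and $\theta_j\le b_j$. The measure $(A\om+dd^c\theta_j)^n$ is carried by $\{\theta_j=s_j\}$ [BT1]. By (C) it is at most $(dd^cs_j)^n$ on $\Om$ and at most $(A\om+dd^cb_j)^n$ on $X\sm\Om$. Hence
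$$\int_{\{\theta_j>-t\}}(A\om+dd^c\theta_j)^n\le A^nV-\m(b_j)+\int_{\Om\cap\{s_j>-t\}}(dd^cs_j)^n.$$
The last integral tends to $0$ as $j\to\infty$. Indeed, $\m(s_j)\le\m(s)$, the measures converge weakly, and for large $i$ the open set $\{s_i<-t\}$ carries almost all of $(dd^cs)^n$. By (G) and (H),
$$\int_X(A\om+dd^c\f)^n\le\int_X(A\om+dd^c\theta)^n\le A^nV-\m(\max(s,Ar)).$$
Since $T(\f)$ has mass $nV$, multilinearity shows that the left hand side equals $A^nV-V+\int_XR(\f)$. Letting $A\to\infty$ we get (\ref{loss}).

Now let $z=\max(\f,2v)\in\F$. Since $z\le v$, the singular part of $(dd^cz)^n$ is at least $(dd^cv)^n$. By (B) this singular part equals $(dd^cs)^n$ for some $s\ge z$. So (\ref{loss}) and the hypothesis show that it equals $(dd^cv)^n$, and that
\begin{equation}\label{total}
\int_XR(\f)+\m(v)=V.
\end{equation}
Let $e\in\F$ solve $(dd^ce)^n=R(z)$. The function $\max(z,v+e)$ lies between $z$ and $v$. By (B) and (C) its Monge-Amp\`ere measure is at least $(dd^cv)^n+R(z)=(dd^cz)^n$. Lemma \ref{basic}, 1) gives
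\begin{equation}\label{vez}
v+e\le z.
\end{equation}

Let $\phi_j\searrow\f$ be bounded and $\om$-psh, and let $\lambda$ be a cluster point of $(\om_{\phi_j}^n)$. We may assume that $\phi_j\le0$. By (G) we have $\lambda\ge R(\f)$. The bounded functions $z_j=\max(\phi_j,2v)$ decrease to $z$. By (C), on $\Om$
$$(dd^cz_j)^n\le\om_{\phi_j}^n+(dd^cz_j^{(t)})^n+\one_S(dd^cz_j)^n,\qquad S=\{z_j=2v\le-t\}.$$
On $S$ inequality (\ref{vez}) gives $e\le z_j/2$. So $S$ lies in $S'=\{4e<z_j-t/2\}$. Since $\m(\max(4e,z_j-t/2))\le\m(4e)$, (C) gives
$$\int_{S'}(dd^cz_j)^n\le4^n\int_{S'}(dd^ce)^n\le4^n\int_{\{e<-t/8\}}(dd^ce)^n=:\ep(t),$$
and $\ep(t)\to0$ as $t\to\infty$. Letting $j\to\infty$, we see that $(dd^cz)^n$ is at most $\lambda+(dd^cz^{(t)})^n$ plus a measure of mass at most $\ep(t)$. Taking singular parts and letting $t\to\infty$ we get $\lambda_s\ge(dd^cv)^n$. Thus $\lambda\ge R(\f)+(dd^cv)^n$, and by (\ref{total}) equality holds. \fin

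\subsection{Construction of the solutions}

We shall obtain a solution as a limit of functions $\Phi(\mu_r+\nu)$, where $\nu$ is a sweeping of $\mu_s$. The main difficulty is to keep the mass of $T$ in the limit. For $\om$-psh $\psi\le0$ and $L>0$ put
$$A_t(\psi)=\int_{\{\psi>-t\}}T(\psi),\qquad J_L(\psi)=\int_0^L\big(nV-A_t(\psi)\big)\,dt=\int_X(-\psi^{(L)})\,T(\psi^{(L)}).$$
For bounded $\om$-psh functions $\phi$ and $\phi'$, integration by parts gives
$$\int_X\phi\,T(\phi)-\int_X\phi'\,T(\phi')=\sum_{j=0}^{n-1}\int_X(\phi-\phi')\,\om_\phi^j\we\om_{\phi'}^{n-1-j}\we\om.$$
So $J_L$ is decreasing in $\psi$. It is also continuous along decreasing sequences, and hence lower semicontinuous in $L^1(X)$. Finally,
\begin{equation}\label{JL}
J_L(\psi)/L\ \searrow\ nV-\int_XT(\psi)\qquad\text{as }L\to\infty.
\end{equation}

\begin{prop}\label{step}
Let $u\in\F$ have a nonzero singular Monge-Amp\`ere measure, and let $\nu=(dd^cu^{(M)})^n$. Let $\si\ge\nu$ be a regular measure on $X$ such that $\si+\nu$ has mass $V$, and let $\si'$ be a regular measure on $\Om$. Then there are sweepings $\nu_k$ of $(dd^cu)^n$ such that:

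$(i)$ $\int\rho\,d\nu_k\to\int\rho\,(dd^cu)^n$;

$(ii)$ the potentials in $\F$ of $\si'+\nu_k$ converge to the potential of $\si'+\nu$;

$(iii)$ the functions $\f_k=\Phi(\si+\nu_k)$ converge to $\f=\Phi(\si+\nu)$;

$(iv)$ $\limsup_kJ_L(\f_k)\le J_L(\f)$ for every $L>0$.
\end{prop}

\demo For rational $0<\eta<1/(2n)$ put $\si_\eta=R((1-\eta)\f)-\nu$. Then $\si_\eta+\nu$ has mass $V$, and
\begin{equation}\label{seta}
\si_\eta\ge(1-n\eta)(\si+\nu)-\nu\ge(1-2n\eta)\si.
\end{equation}
Apply Theorem \ref{U} to $\si'$ and to the restrictions of $\si$ and of all the $\si_\eta$ to $\Om$. This gives $(i)$.

By that theorem and Remark \ref{closed}, any cluster point $\psi$ of $(\f_k)$ satisfies $R(\psi)\ge\si+\nu$ on $X$. The right hand side has mass $V$, so $\psi=\f$ by (E). This proves $(iii)$. In the same way $\Phi(\si_\eta+\nu_k)\to(1-\eta)\f$ for each $\eta$. Statement $(ii)$ follows likewise from Lemma \ref{basic}, 4) and the uniqueness in (A). We prove $(iv)$ in two steps.

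\smallskip
\emph{Step 1.} Fix $\eta$, and write $\psi_k=\Phi(\si_\eta+\nu_k)$ and $\psi=(1-\eta)\f$. We use the inequality $\om_\psi\ge\eta\om$ to show that
\begin{equation}\label{At}
\liminf_kA_t(\psi_k)\ge A_t(\psi)\qquad\text{for every }t>0.
\end{equation}
Choose positive $\ga_k\to0$ with $\si_\eta(\{\psi_k\le\psi-\ga_k\})\to0$. Put
$$G_k=\{\psi_k<\psi-\ga_k\},\quad q_k=\max(\psi_k,\psi-2\ga_k),\quad b_k=\max\Big(\psi_k,\frac{\psi+q_k-\ga_k}2\Big).$$
In the definition of $b_k$ the first function is the larger one on $\{\psi_k>\psi-\ga_k\}$, and the second is the larger one on $G_k$. Hence
$$R(b_k)\ge\one_{\{\psi_k>\psi-\ga_k\}}\,\si_\eta+(\eta/2)^n\,\one_{G_k}T(q_k).$$
Both $b_k$ and $q_k$ lie between $\psi-2\ga_k$ and $\hat\psi_k\searrow\psi$, so they converge to $\psi$ in capacity. By (G), $R(b_k)\to\si_\eta+\nu$ weakly. The set $X\sm\Om$ is closed and $\nu$ does not charge it, so
$$\limsup_k\int_{X\sm\Om}R(b_k)\le\si_\eta(X\sm\Om).$$
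Since $T(q_k)$ is supported in $X\sm\Om$, it follows that $\int_{G_k}T(q_k)\to0$. Up to a pluripolar set, $X\sm G_k$ lies in the plurifine open set $\{\psi_k>\psi-2\ga_k\}$, where $q_k=\psi_k$. So $A_t(\psi_k)\ge A_t(q_k)-o(1)$, and (G) gives (\ref{At}).

\smallskip
\emph{Step 2.} We have $A_t((1-\eta)\f)\ge(1-\eta)^nA_t(\f)$. So if $\eta_k\to0$ slowly enough, the functions $\psi_k:=\Phi(\si_{\eta_k}+\nu_k)$ satisfy
\begin{equation}\label{diag}
\psi_k\to\f,\qquad\liminf_kA_s(\psi_k)\ge A_s(\f)\quad\text{for all rational }s>0.
\end{equation}
We compare them with $\f_k$. Define $\ep_k\to0$ by $(1-2n\eta_k)2^{\ep_k}=1$. By Lemma \ref{basic}, 3) there are positive $\ga_k\to0$ such that $\si(F_k)\to0$, where
$$F_k=\{\f_k<(1-\ep_k)\psi_k-\ga_k\}.$$
For large $k$ let
$$\chi_k=\Phi\big(\nu_k+2\one_{F_k}\si+c_k\si\big),\qquad y_k=(1-\ep_k)\psi_k+\ep_k\chi_k-\ga_k,$$
where $c_k\ge0$ is chosen so that the total mass is $V$.

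Write $\si=p\,(\si+\nu_k)$ with a density $0\le p\le1$. By (\ref{seta}) and (F), on $F_k$ we have
$$R(y_k)\ge(1-2n\eta_kp)^{1-\ep_k}(1+p)^{\ep_k}(\si+\nu_k)\ge R(\f_k).$$
For the last inequality, note that the logarithm of the factor is concave in $p$ and nonnegative at $p=0$ and at $p=1$. Since $\{\f_k<y_k\}\subset F_k$, (C) gives $R(\max(\f_k,y_k))\ge R(\f_k)$. By (E) these two functions differ by a constant. They agree on $X\sm F_k$, which is not pluripolar. Hence $y_k\le\f_k$.

Let $s<t$ with $s>0$ rational. By the Chern-Levine-Nirenberg inequality the integrals $\int_{\{\psi_k>-s\}}(-\chi_k)\,T(\psi_k)$ are bounded. So the part of $\{\psi_k>-s\}$ on which $y_k\le-t$ has $T(\psi_k)$-measure tending to $0$. Also $T(y_k)\ge(1-\ep_k)^nT(\psi_k)$. By (\ref{diag}) we get $\liminf A_t(y_k)\ge A_s(\f)$. Letting $s\nearrow t$ and using Fatou's lemma,
$$\limsup_kJ_L(\f_k)\le\limsup_kJ_L(y_k)\le J_L(\f).$$
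\fin

\noindent Proof of $(iii)\Rightarrow(i)$ in Theorem \ref{main}. If $\mu_s=0$, apply Proposition \ref{crit} to $\Phi(\mu)-1$ and $v=0$. So assume $\mu_s\ne0$.

We first find $u\in\F$ with $(dd^cu)^n=\mu_s$. By $(iii)$ we can write $\mu_s=\sum_j\mu_j$, where $\mu_j$ is carried by a ball $B_j\Subset\Om$ and is dominated by the Monge-Amp\`ere measure of a function in $\F(B_j)$. By (B), $\mu_j$ has a potential in $\F(B_j)$. By [CKZ], Theorem 2.1 and Remark 2.4, the maximal subextension of this potential belongs to $\F$ and has the same measure $\mu_j$. (It is taken to be zero on the other components of $\Om$.) By (B) again, every finite sum of the $\mu_j$ has a potential in $\F$. Group the $\mu_j$ into finite blocks so that the $n$-th roots of the masses of the blocks are summable. The sum of the potentials of the blocks belongs to $\F$, and its measure dominates $\mu_s$. One more application of (B) gives $u$.

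Next we construct sweepings $\nu^1,\nu^2,\dots$ of $\mu_s$, starting from $\nu^1=(dd^cu^{(1)})^n$. Put $\f^j=\Phi(\mu_r+\nu^j)$, let $v^j\in\F$ be the potential of $\nu^j$, and let
$$d_j=\int(-\rho)\,d\mu_s-I(v^j)\ge0.$$
Fix $\ep>0$ and a metric $\mathrm{dist}$ on $L^1_{loc}(\Om)$. When $\nu^i$ has been chosen, use (E) and (\ref{JL}) to choose $L_i$ with $J_{L_i}(\f^i)<L_i/i$. Use Lemma \ref{basic}, 4) to choose $\delta_i>0$ such that $I(v)\ge I(v^i)-1/i$ whenever $v\in\F$ and $\mathrm{dist}(v,v^i)\le\delta_i$. We require that
\begin{equation}\label{ind}
J_{L_i}(\f^j)<L_i/i,\quad\mathrm{dist}(v^j,v^i)<\delta_i\quad(i\le j),\qquad\|\f^j-\f^1\|_{L^1(X)}<\ep,
\end{equation}
and that $d_{j+1}\le d_j/2+2^{-j}$.

Suppose that $\nu^j$ has been constructed. Each nonzero term of $\nu^j$ can be written as $2\nu$ with $\nu=(dd^c\tilde u^{(M)})^n$, where $\tilde u$ is a multiple of the function defining that term. Replace one of the two copies of $\nu$ by the measure $\nu_k$ of Proposition \ref{step}. Here $\si'$ is the rest of the current sweeping and $\si=\mu_r+\si'$, so that $\si\ge\nu$. The result is again a sweeping of $\mu_s$. For large $k$ the finitely many strict inequalities (\ref{ind}) persist. Do this for the terms of $\nu^j$ one after another, and call the result $\nu^{j+1}$. By part $(i)$ of the proposition we can arrange that $d_{j+1}\le d_j/2+2^{-j}$.

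Let $(\f,v)$ be a cluster point of the sequence $(\f^j,v^j)$. Then $v\in\F$. By Lemma \ref{basic}, 2) we have $\f^j\le v^j$, so $\f\le v$ on $\Om$. By Remark \ref{closed}, $R(\f)\ge\mu_r$. By semicontinuity $J_{L_i}(\f)\le L_i/i$ for all $i$, so $T(\f)$ has mass $nV$ by (\ref{JL}).

Since $d_i\to0$, the choice of the $\delta_i$ gives $I(v)\ge\int(-\rho)\,d\mu_s$. On the other hand (\ref{sw}) and semicontinuity give
$$\int(-\chi)(dd^cv)^n\le\int(-\chi)\,d\mu_s\qquad\text{for all }\chi\in\E_0.$$
Take $\chi=\rho\pm\tau\zeta$, where $\zeta$ is a test function and $\tau>0$ is small. It follows that $(dd^cv)^n=\mu_s$.

Proposition \ref{crit}, applied to $\f-1$, now shows that $\f\in DMA(X,\om)$ and $MA(\f)=R(\f)+\mu_s\ge\mu$. Both sides have mass $V$, so $MA(\f)=\mu$.

Finally, $\sup_X\f=0$ and $\|\f-\f^1\|_{L^1}\le\ep$, where $\ep$ is arbitrary. The function $\f^1$ is not a solution, because its measure is regular. So there are infinitely many normalized solutions. \fin

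\subsection{Necessity of the local condition}

\noindent Proof of $(i)\Rightarrow(ii)$ in Theorem \ref{main}. Given $x\in X$, apply Lemma \ref{cells} with $\lambda=\mu+\delta_x$, so that $x\in\Om$. Let $\mu=MA(\f)$ with $\f\le-1$, and take continuous negative $\om$-psh functions $\phi_k\searrow\f$ [BK].

Let $H_k$ be $\phi_k$ on $X\sm\Om$, and on $\Om$ let it be the maximal psh function with boundary values $\phi_k$. It is continuous [W] and $\om$-psh, and the $H_k$ decrease to some function $H$. Let $v_k\in\F$ be the potential of $\one_\Om\om_{\phi_k}^n$. By Lemma \ref{basic}, 2) we have $\phi_k\le v_k$, so $v_k$ is bounded. The comparison principle [BT1] gives $H_k+v_k\le\phi_k$. Passing to a cluster point $v\in\F$ of $(v_k)$ we obtain
\begin{equation}\label{Hv}
H+v\le\f\quad\text{on }\Om.
\end{equation}

For $l\ge j$ let $\theta_{j,l}$ be the largest $\om$-psh function below $\min(\phi_j,H_l)$. Then $\phi_l\le\theta_{j,l}\le\phi_j$. Its measure is carried by the contact set, so by (C) it vanishes on $\Om\cap\{\theta_{j,l}<\phi_j\}$. Moreover
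$$\ep_j:=\sup_{l\ge j}\int_{X\sm\Om}\om_{\theta_{j,l}}^n\longrightarrow0.$$
Otherwise some sequence of these functions would decrease to $\f$ while keeping a definite mass on the closed set $X\sm\Om$, which is $\mu$-null.

Fix $j$ and $t>8\sup_X|\phi_j|$, and let $S=\Om\cap\{\phi_k\le2v\}\cap\{\phi_k\le-t\}$. By (\ref{Hv}), $H\le\phi_k/2$ on $S$. So $S$ lies in the union of the sets $S_l=\{\theta_{j,l}<\phi_k/4-t/8\}$, which increase with $l$. On $S_l$ we have $\theta_{j,l}<\phi_j$. The comparison principle on $X$ [GZ] gives
$$\int_{S_l}\om_{\phi_k}^n\le4^n\int_{S_l}\om_{\phi_k/4}^n\le4^n\int_{S_l}\om_{\theta_{j,l}}^n\le4^n\ep_j.$$
Hence on $\Om$ the measure $\om_{\phi_k}^n$ is at most
$$(dd^c\max(\phi_k,2v))^n+(dd^c\phi_k^{(t)})^n$$
plus a measure of mass at most $4^n\ep_j$. Let $k\to\infty$, take singular parts, and let $j\to\infty$. We get $\mu_s\le(dd^c\max(\f,2v))^n$. By (A), $\mu_r$ has a potential in $\F$. So $\mu$ is dominated by the measure of a function in $\F$, and (B) gives $\mu=(dd^cu)^n$ on $\Om$ with $u\in\F$. \fin

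\subsection{Consequences}

We return to the K\"ahler form $\om$. Condition $(ii)$ of Theorem \ref{main} does not involve it.

\begin{cor}
The cone $\mathcal M(X)=\{c\,MA(\f):c\ge0,\ \f\in DMA(X,\om)\}$ does not depend on $\om$. If $\mu_j\in\mathcal M(X)$ and a finite positive measure $\mu$ is absolutely continuous with respect to $\sum_j\mu_j$, then $\mu\in\mathcal M(X)$. In particular the range of $MA$ is convex, and it contains every measure of mass $V$ whose singular part is atomic.
\end{cor}

\demo The first statement follows from the theorem. For the second we may assume that $\sum\mu_j$ is finite, and we take $\Om$ as in Lemma \ref{cells} for this measure. By Section 4.4, $\mu_j=(dd^cu_j)^n$ with $u_j\in\F$. For small $\ep_j>0$ the function $w=\sum\ep_ju_j$ belongs to $\F$, and $\mu$ satisfies $(iii)$ with this $w$. Regular measures and Dirac masses satisfy $(ii)$, which gives the last statement. \fin

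On $\mathbb P_n$ the $\om_{FS}$-psh functions correspond to the Lelong class $\mathcal L(\C^n)$. So condition $(iii)$ gives the following complement to [CKZ], Theorem 4.11, where the measure was assumed to be regular.

\begin{cor}
Let $D\Subset\C^n$ be hyperconvex and let $u\in\F(D)$ have mass $1$. Then some function in $\mathcal L(\C^n)$ has a globally well defined Monge-Amp\`ere measure equal to $\one_D(dd^cu)^n$.
\end{cor}

This function cannot in general be a subextension of $u$.

\begin{exa}
The Green function of [CKZ], Example 4.14, has the measure $\frac12(\delta_{(1,0)}+\delta_{(-1,0)})$, and all its subextensions in $\mathcal L(\C^2)$ have a logarithmic pole along $\{z_2=0\}$. The function $\frac12\log\max(|z_1^2-1|,|z_2|^2)$ belongs to $\mathcal L(\C^2)$ and has the same measure, but its singularities at the two points are different.
\end{exa}

\begin{remark}
In Theorem \ref{main} one cannot require the local potentials of $\om_\f$ to belong to $\E$. For a regular measure such a solution would differ from $\Phi(\mu)$ by a constant, and $\Phi(\mu)$ need not have this property [CGZ].
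\end{remark}

\begin{remark}
The theorem reduces the description of the global range to that of the local one. We do not give an intrinsic description of the latter. Nor do we claim that the solutions are locally bounded outside the support of $\mu$.
\end{remark}

\end{document}
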